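# Optimal Discrepancy and Energy of Greedy Sequences by Orthogonal Decompositions

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies sequences in which each new point is placed so as to minimize the discrepancy or the energy of the configuration built so far. We prove that Kritzinger's greedy sequence in the unit interval has star discrepancy at most $(\log N+2)/N$ and $L^2$-discrepancy at most $\sqrt{\log N+2}/N$. Both orders are best possible, which confirms a conjecture of Kritzinger. The $L^2$-bound extends to every target distribution on the interval and gives the sharp worst-case rate of kernel herding for the distance kernel. We also show that greedy sequences on a closed surface minimize the Green energy up to $O(N)$ and converge at the optimal rate $N^{-1/2}$ in the Wasserstein distance. This includes the logarithmic energy on the sphere.

The proofs compare the greedy algorithm with the gradient flow of a one-homogeneous functional. The flow has the structure found by Bungert, Burger, Chambolle and Novaga for nonlinear spectral decompositions: subgradients persist in time. This splits the error into mutually orthogonal increments, one for each point.

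## 1 Introduction

Sequences whose initial segments are all evenly distributed are basic objects in numerical integration, interpolation and number theory. The classical examples rely on digit expansions or continued fractions. An alternative that needs no arithmetic is to put each new point where the potential of the previous ones is smallest. This rule produces the Leja points of potential theory (cf. [13]), is known as kernel herding in machine learning (cf. [7, 1]), and was proposed by Steinerberger as a source of low discrepancy sequences (cf. [23, 5]). In experiments it competes with the best classical constructions, whereas the standard analysis only shows that it is as good as random sampling.

A prominent instance concerns the quantities
$$
D_N^*=\frac1N\sup_{[0,1]}|g_N|,\qquad L_{2,N}=\frac1N\|g_N\|_{L^2(0,1)},\qquad g_N(y)=Ny-\#\{i\le N: x_i\le y\}.
$$
Every sequence in $[0,1]$ has $D_N^*\ge c\log N/N$ infinitely often (Schmidt [21]) and $L_{2,N}\ge c\sqrt{\log N}/N$ infinitely often (Roth [20], Proinov [19]). Kritzinger [11] chose each $x_N$ to minimize $L_{2,N}$. He proved $L_{2,N}=O(N^{-1/2})$ and conjectured that the optimal orders are attained. Steinerberger [25] identified the rule with greedy minimization of the Wasserstein distance and obtained a power saving over the square root bound for an integrated form of the discrepancy. Clément [8] gave extensive numerical evidence. To the best of our knowledge, no bound of the form $N^{-1+o(1)}$ has been proved. On the circle, certain symmetric starts lead to van der Corput sequences (cf. [17]), and the case of general starts was posed as a problem in [5]. The related question of fast rates for herding in infinite-dimensional spaces was left open in [1].

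There is a similar gap in two dimensions. For greedy minimization of the Green energy on a closed manifold, Brown and Steinerberger [5] proved the optimal Wasserstein rate in dimension at least three, but lost a factor $\sqrt{\log N}$ on surfaces. On the sphere $\mathbb S^d$, Bilyk, Mastrianni, Matzke and Steinerberger [3] obtained the optimal order of the second term of the Riesz $s$-energy for $0<s<d$. This range excludes the logarithmic energy on $\mathbb S^2$, the subject of Smale's seventh problem [22].

We close both gaps. Our main result (Theorems 4.1 and 4.3) is that Kritzinger's sequence, started from any $k\ge0$ points, satisfies
$$
D_N^*\le\frac{\log N+k+2}{N},\qquad L_{2,N}\le\frac{\sqrt{\log N+k^2+2}}{N}\qquad\text{for all }N.
$$
On surfaces we determine the energy up to $O(N)$ and remove the logarithm from the Wasserstein bound (Theorem 5.3 and Corollary 5.4). We make no claim about cubes of higher dimension or about smoother kernels.

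The key idea comes from Bungert, Burger, Chambolle and Novaga [6]. They showed that if the subgradients of minimal norm of a one-homogeneous functional are eigenvectors, then subgradients persist along the gradient flow, the flow solves a variational problem, and it has orthogonal spectral increments. A greedy sequence is an explicit Euler scheme for such a flow. We stop the scheme after $j$ steps and run the exact flow for the remaining time $N-j$. By persistence, the next greedy point is still a minimizer of the resulting function, and this makes the differences between consecutive functions orthogonal.

The variational problem that arises is partial balayage, also known as the divisible sandpile (cf. [9, 14]). In this language, persistence is a version of the exclusion rule that Lieb, Rougerie and Yngvason [16] used for density bounds in Coulomb systems. Our contribution is to apply it to all initial segments with one common horizon, and to estimate the resulting increments.

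Section 2 introduces greedy sequences and their relation to gradient flows. In Section 3 we construct the decompositions. Section 4 contains the discrepancy estimates, and Section 5 treats surfaces.

## 2 Greedy sequences and one-homogeneous functionals

We first fix the two settings and then explain the mechanism they share. Throughout, $\log$ is the natural logarithm and $k\ge0$ is the number of freely chosen initial points. Ties may be broken arbitrarily.

### 2.1 Notation

Let $\mu$ be a probability measure on $[0,1]$ with distribution function $F$. We put
$$
A(y):=\frac12\int|y-z|\,d\mu(z),\qquad g_N(y):=NF(y)-\#\{i\le N:x_i\le y\}.
$$
The function $A$ is convex, with $A'=F-\frac12$ and $A''=\mu$.

**Definition 2.1 (Greedy sequences on the interval).** A sequence in $[0,1]$ is *greedy for $\mu$* if for each $j\ge k$ there is $t_j\in[j,j+1]$ such that $x_{j+1}$ minimizes
$$
W_j(y):=t_jA(y)-\frac12\sum_{i\le j}|y-x_i|
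$$
over $[0,1]$.

Since $W_j$ is nonincreasing on $(-\infty,0]$ and nondecreasing on $[1,\infty)$, the point $x_{j+1}$ minimizes $W_j$ over all of $\mathbb R$.

**Example 2.2.** Let $h=g_j+F$. As a function of $y=x_{j+1}$ we have
$$
\|g_{j+1}\|_{L^2}^2=\int_0^yh^2+\int_y^1(h-1)^2 .
$$
Its derivative is $2h(y)-1$, which equals $2W_j'(y)$ for $t_j=j+1$. Hence Kritzinger's sequences are greedy for Lebesgue measure. The choices $t_j=j$ and $t_j=j+1$ also give the two usual forms of herding for the kernel $1-|x-y|$. The herding error, or maximum mean discrepancy, equals $\sqrt2\,\|g_N\|_{L^2}/N$.

In the second setting, $M$ is a closed connected smooth Riemannian manifold whose volume measure $\mu$ has mass one. Its Green function is determined by $\Delta G(\cdot,x)=\mu-\delta_x$ and $\int G(\cdot,x)\,d\mu=0$. We write $G\tau=\int G(\cdot,z)\,d\tau(z)$ and
$$
w_j:=\sum_{i\le j}G(\cdot,x_i),\qquad E_N:=\sum_{\substack{i,j\le N\\ i\ne j}}G(x_i,x_j).
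$$

**Definition 2.3 (Greedy sequences on manifolds).** A sequence in $M$ is *greedy* if $x_1,\dots,x_k$ are distinct and $x_{j+1}$ minimizes $w_j$ for each $j\ge k$.

### 2.2 Persistence of subgradients

Let $K$ be a bounded closed convex subset of a Hilbert space and $J(u)=\sup_{q\in K}\langle q,u\rangle$. Then $\partial J(u)=\{q\in K:\langle q,u\rangle=J(u)\}$. The gradient flow $\partial_tu=-p$ selects the element $p(t)$ of minimal norm in $\partial J(u(t))$, and $\frac d{dt}J(u)=-\|p\|^2$ (cf. [4]). As observed in [6], an element $p\in K$ is an eigenvector, in the sense that $p\in\partial J(p)$, exactly when
$$
\langle p,p-q\rangle\ge0\qquad\text{for all }q\in K. \tag{2.1}
$$
The next statement is the argument of [6], applied to an arbitrary initial subgradient.

**Proposition 2.4 (Persistence).** If every $p(t)$ satisfies (2.1), then $\partial J(u(s))\subset\partial J(u(t))$ for $s\le t$.

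*Proof.* Let $q\in\partial J(u(s))$. The function $J(u(t))-\langle q,u(t)\rangle$ is nonnegative and vanishes at $t=s$. Its derivative is $-\langle p(t),p(t)-q\rangle\le0$, so it remains zero. ∎

Averaging over $s$ gives $u(0)-u(t)\in t\,\partial J(u(t))$. Thus $u(t)$ minimizes $\frac12\|u-u(0)\|^2+tJ(u)$.

**Example 2.5.** Let $M$ be the circle, and consider functions of mean zero with the norm $\|u'\|_{L^2}$. Let $K$ consist of the functions $-G\tau$, where $\tau$ is a probability measure. Then $J(u)=-\min u$, and subgradients correspond to measures carried by the minimizers of $u$. Hence $w_{j+1}=w_j+G(\cdot,x_{j+1})$ is an Euler step of length one.

For the subgradient of minimal norm, $G\tau$ is constant on the support of $\tau$. It is convex on the complementary arcs, so this constant is its maximum. This is (2.1). The flow started at $w_j$ therefore arrives after time $N-j$ at the solution of the obstacle problem
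$$
u_j=w_j+G\tau_j,\qquad \tau_j\ge0\text{ has mass }N-j\text{ and is carried by }\operatorname{argmin}u_j, \tag{2.2}
$$
and $x_{j+1}$ minimizes $u_j$ by Proposition 2.4.

Point masses on a surface have infinite energy and fall outside this Hilbert space setting. We shall therefore derive all the properties we need directly from the obstacle problem, normalizing $u_j$ to vanish on the contact set.

## 3 Orthogonal decompositions by obstacle problems

From now on the horizon $N$ is fixed. The following notion records what we need about the increments $u_j-u_{j-1}$ in (2.2).

**Definition 3.1 (Nested decomposition).** A *nested decomposition* for $x_1,\dots,x_N$ consists of functions $f_j\ge0$ and probability measures $\sigma_j$, $1\le j\le N$. With $u_j:=f_1+\dots+f_j$, $u_0:=0$ and $Z_j:=\{u_j=0\}$, they are required to satisfy

1. $\Delta f_j=\sigma_j-\delta_{x_j}$,
2. $\sigma_1+\dots+\sigma_N=N\mu$,
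3. $\sigma_j$ is carried by $Z_{j-1}$,
4. $x_j\in Z_{j-1}$ for $j>k$.

One may picture a unit mass at $x_j$ being spread over the space that is still vacant, with final distribution $\sigma_j$. Since $f_i$ vanishes on $Z_{j-1}$ for $i<j$, properties 3 and 4 give the *orthogonality relation*
$$
\int f_i\,d(\delta_{x_j}-\sigma_j)=0\qquad\text{for }i<j,\ j>k. \tag{3.1}
$$

### 3.1 The interval

In one dimension the obstacle problem is solved by a convex envelope.

**Proposition 3.2.** A sequence that is greedy for $\mu$ admits a nested decomposition by bounded Lipschitz functions on $\mathbb R$.

*Proof.* For $0\le j\le N$ let
$$
V_j:=NA-\frac12\sum_{i\le j}|\cdot-x_i|,
$$
let $C_j$ be the largest convex minorant of $V_j$ on $\mathbb R$, and put $u_j:=V_j-C_j$. The function $V_j(y)-\frac12(N-j)|y|$ is bounded. Hence $u_j$ is bounded, Lipschitz and nonnegative. Moreover, $C_0=NA$ and $C_N$ is constant. The envelope $C_j$ is locally affine on $\{u_j>0\}$, since otherwise it could be increased by inserting a short chord.

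Let $\kappa=\frac12|\cdot-x_j|$. Then $C_j+\kappa$ is a convex minorant of $V_{j-1}$, so
$$
f_j:=u_j-u_{j-1}=C_{j-1}-C_j-\kappa\ge0 .
$$
We claim that $C_{j-1}-C_j=\kappa+f_j$ is convex. Near a point with $f_j>0$ it is convex because $C_j$ is affine there. At a point with $f_j=0$ it is touched from below by $\kappa$. So it is continuous and has a local supporting line at every point, which proves the claim.

Thus $\sigma_j:=C_{j-1}''-C_j''$ is a nonnegative measure, and property 1 holds. Its mass is one because $f_j$ is bounded. Summation gives property 2, and also $\sigma_j\le C_{j-1}''$, which implies property 3.

Finally, let $k<j\le N$. We have $V_{j-1}=W_{j-1}+(N-t_{j-1})A$ with $t_{j-1}\le N$. Therefore $\min W_{j-1}+(N-t_{j-1})A$ is a convex minorant of $V_{j-1}$ that touches it at $x_j$. This gives property 4. ∎

### 3.2 Closed surfaces

Now let $\dim M=2$. The Green function is smooth off the diagonal and tends to $+\infty$ on it. In particular, $G\ge-C$.

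**Proposition 3.3.** A greedy sequence on a closed surface admits a nested decomposition such that
$$
u_j\le w_j-\min w_j\qquad\text{for }0\le j\le N. \tag{3.2}
$$

*Proof.* We first construct $h_j\in W^{2,p}(M)$, for all $p<\infty$, such that
$$
u_j:=w_j+h_j\ge0,\qquad Z_j\ne\emptyset,\qquad \Delta h_j=N-j-N\mathbf 1_{Z_j}. \tag{3.3}
$$
We take $h_0=0$ and $h_N=-\min w_N$. The set $Z_N$ is null, since $\Delta w_N=N$ away from the poles.

For $0<j<N$, choose a smooth $\psi\ge-w_j$ that agrees with $-w_j$ on $\{\psi\ge-R\}$, where $R$ is large. Let $h_j$ minimize
$$
\int\Big(\frac12|\nabla h|^2+(N-j)h\Big)\,d\mu\qquad\text{over }h\in H^1(M),\ h\ge\psi .
$$
By the standard theory of the obstacle problem (cf. [10]), a minimizer exists and lies in $W^{2,p}$ for all $p<\infty$. Furthermore, $\tau:=N-j-\Delta h_j$ is nonnegative and vanishes off the contact set $\{h_j=\psi\}$. This set is nonempty because $\int\tau\,d\mu=N-j>0$.

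Since $\int h_j\,d\mu\ge-\int w_j\,d\mu=0$, we have $h_j=\int h_j\,d\mu+G(\tau\mu)\ge-CN$. For $R>CN$ the contact set therefore equals $Z_j$. Almost everywhere on $Z_j$ we have $0=\Delta u_j=N-\tau$. This proves (3.3).

Next we note a comparison principle. Let $h:M\to(-\infty,\infty]$ be continuous and integrable, with $h\ge-w_j$ and $\Delta h\le N-j$ as distributions. The open set $\{h_j>h\}$ misses $Z_j$, so it is not all of $M$, and $h_j-h$ is subharmonic on it. By the maximum principle it is empty. Hence $h_j\le h$.

The choice $h=-\min w_j$ gives (3.2), and hence property 4. Comparing $h_{j-1}$ with $h=G(\cdot,x_j)+h_j$ gives $f_j:=u_j-u_{j-1}\ge0$, where we read $f_j$ as $G(\cdot,x_j)+h_j-h_{j-1}$ at the earlier poles. Thus $Z_j\subset Z_{j-1}$. By (3.3), the measure $\sigma_j:=N\mathbf 1_{Z_{j-1}\setminus Z_j}\,\mu$ has mass one, and properties 1 to 3 hold. ∎

## 4 Discrepancy of greedy sequences

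In this section we use the decomposition of Proposition 3.2. Since $f_j$ is bounded, property 1 gives
$$
f_j'(y)=\sigma_j((-\infty,y])-\mathbf 1_{\{y\ge x_j\}}, \tag{4.1}
$$
where we take right derivatives. So $|f_j'|\le1$, the derivative vanishes outside $[0,1]$, and $f_j$ is nondecreasing to the left of $x_j$ and nonincreasing to the right. By property 2,
$$
g_N=f_1'+\dots+f_N'. \tag{4.2}
$$
The bounds below are trivial for $N\le k$, so we assume $N>k$ in the proofs.

### 4.1 The $L^2$-discrepancy

**Theorem 4.1 ($L^2$-discrepancy).** Let $\mu$ be any probability measure on $[0,1]$. Every sequence that is greedy for $\mu$ satisfies
$$
\|g_N\|_{L^2}^2\le\log N+k^2+2\qquad\text{for all }N\ge1.
$$

*Proof.* Integration by parts gives $\int f_i'f_j'=\int f_i\,d(\delta_{x_j}-\sigma_j)$. By (3.1) and (4.2),
$$
\|g_N\|_{L^2}^2=\|u_k'\|_{L^2}^2+\sum_{j=k+1}^N\|f_j'\|_{L^2}^2 .
$$
The first term is at most $k^2$, and the term with $j=N$ is at most one. For $k<j<N$, the function $f_j$ is 1-Lipschitz and vanishes at $x_{j+1},\dots,x_N$. Therefore
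$$
\|f_j'\|_{L^2}^2=f_j(x_j)-\int f_j\,d\sigma_j\le f_j(x_j)\le\rho_j:=\min_{j<l\le N}|x_j-x_l| .
$$
If $m$ indices satisfy $\rho_j\ge\rho>0$, then the corresponding points together with $x_N$ are $m+1$ points of $[0,1]$ at mutual distance at least $\rho$. Thus the $m$-th largest of the $\rho_j$ is at most $1/m$, and $\sum_j\rho_j\le1+\log N$. ∎

### 4.2 The star discrepancy

For the uniform bound we follow a single point $y\notin\{x_1,\dots,x_N\}$ through the decomposition. Let $\ell_j\in[0,\infty]$ be the length of the component of $\{u_j>0\}$ that contains $y$, with $\ell_j=0$ if $u_j(y)=0$. The sequence $(\ell_j)$ is nondecreasing. The next lemma shows that mass can pass through $y$ only if this component grows.

**Lemma 4.2.** Let $j>k$ and $\ell_{j-1}>0$.

1. If $\ell_{j-1}=\infty$, then $f_j'(y)=0$.
2. If $\ell_j<\infty$, then $|f_j'(y)|\le1-\ell_{j-1}/\ell_j$.

*Proof.* Let $(c,d)$ be the component of $\{u_{j-1}>0\}$ that contains $y$. By properties 3 and 4, it carries no mass of $\sigma_j$ and does not contain $x_j$. So $f_j$ is affine on $(c,d)$. As $f_j$ is bounded, the first statement follows.

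For the second statement we may assume $x_j\le c$, by reflection. Then $f_j'(y)=-m$ with $m=\sigma_j([d,\infty))$, and we may assume $m>0$. By (4.1),
$$
f_j'\le-m\quad\text{on }(x_j,d),\qquad f_j'\le1-m\quad\text{on }(-\infty,x_j).
$$
Since $f_j(d)\ge0$, we get $f_j(s)\ge m(d-s)>0$ for $x_j\le s<d$. For $s<x_j$ we get
$$
f_j(s)\ge m(d-x_j)-(1-m)(x_j-s)=(d-x_j)-(1-m)(d-s).
$$
Let $a$ be the left endpoint of the component of $\{u_j>0\}$ that contains $y$. Then $a<x_j$ and $f_j(a)=0$. Taking $s=a$ yields
$$
\ell_{j-1}\le d-x_j\le(1-m)(d-a)\le(1-m)\ell_j .\qquad∎
$$

**Theorem 4.3 (Star discrepancy).** Let $\mu$ be a probability measure on $[0,1]$ with density at most $\Lambda$. Every sequence that is greedy for $\mu$ satisfies
$$
\sup_y|g_N(y)|\le\log(\Lambda N)+k+2\qquad\text{for all }N\ge1 .
$$

*Proof.* By right continuity it suffices to consider $y\notin\{x_1,\dots,x_N\}$. Since $\sigma_j\le N\mu$ has no atoms, all $f_j$ are differentiable at $y$. We first claim that
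$$
0<\ell_j<\infty\quad\Longrightarrow\quad\frac1{\Lambda N}\le\ell_j\le1. \tag{4.3}
$$
The function $u_j$ is constant on $(-\infty,0]$ and on $[1,\infty)$, so a bounded component lies in $[0,1]$. For the lower bound, choose $i\le j$ with $f_i(y)>0$. This function vanishes at both endpoints of the component. By its monotonicity on either side of $x_i$, it vanishes everywhere outside the component. Hence $\sigma_i$ is carried by the closure of the component, and $\sigma_i\le N\mu$ gives $1\le\Lambda N\ell_j$.

We now estimate the terms in (4.2). Those with $j\le k$ contribute at most $k$. For $j>k$ there are four cases.

- If $\ell_j=0$, then $y$ minimizes $f_j$, so $f_j'(y)=0$.
- If $\ell_{j-1}=\infty$, then $f_j'(y)=0$ by Lemma 4.2.
- At most one index has $\ell_{j-1}=0<\ell_j$, and at most one has $0<\ell_{j-1}<\ell_j=\infty$. Together they contribute at most $2$.
- Every other index has $0<\ell_{j-1}\le\ell_j<\infty$, and Lemma 4.2 gives $|f_j'(y)|\le\log(\ell_j/\ell_{j-1})$.

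The last bounds telescope, and by (4.3) their sum is at most $\log(\Lambda N)$. ∎

**Corollary 4.4 (Kritzinger's conjecture).** For any initial points, Kritzinger's sequence satisfies $D_N^*=O(\log N/N)$ and $L_{2,N}=O(\sqrt{\log N}/N)$.

**Remark 4.5 (Kernel herding).** By Example 2.2 and Theorem 4.1, herding with the kernel $1-|x-y|$ has error at most $\sqrt{2\log N+4}/N$ for every target distribution on $[0,1]$. By [20, 19], no sequence with equal weights has a better order for the uniform distribution.

**Remark 4.6 (The circle).** On $\mathbb R/\mathbb Z$ we have $G(x,y)=\frac12B_2(\{x-y\})$, the Bernoulli kernel considered in [5]. The proof of Proposition 3.2 applies with
$$
V_j(y)=w_j(y)+\tfrac12(N-j)y^2,\qquad \kappa(y)=\tfrac12y^2-G(y,x_j),
$$
and yields periodic functions $f_j\ge0$ with sum $w_N-\min w_N$. They all vanish at a minimizer $z$ of $w_N$. Since $f_j$ has a concave kink at $x_j$ and is $C^1$ elsewhere, we have $z\ne x_j$ and $f_j'(z)=0$. Restricting to $[z,z+1]$ and extending by zero gives a nested decomposition on an interval, to which both proofs above apply. Hence, for every start,
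$$
\sum_{i,j\le N}G(x_i,x_j)=\|w_N'\|_{L^2}^2\le\log N+k^2+2,
$$
and every arc has discrepancy at most $2(\log N+k+2)/N$.

## 5 Energy of greedy sequences on surfaces

We now consider a greedy sequence on a closed surface, with the decomposition of Proposition 3.3. Constants may depend on $M$ and on $x_1,\dots,x_k$, but not on $N$.

### 5.1 Estimates for the increments

Let $p_t$ be the heat kernel, $P_t$ the heat semigroup, and $G_t:=P_tG=\int_t^\infty(p_s-1)\,ds$. Then $G_t$ and $G_s-G_t$ are positive semidefinite for $0<s<t$, and
$$
-C\le G_t\le G+t. \tag{5.1}
$$
We use the standard estimates $p_t\le C$ for $t\ge1$ and
$$
p_t(x,x)=\frac1{4\pi t}+O(1),\qquad G_t(x,x)=\frac1{4\pi}\log\frac1t+O(1)\qquad(0<t\le2). \tag{5.2}
$$
We also use the Harnack inequality of Li and Yau [15] in the form
$$
P_tf(x)\le C\,P_{2t}f(y)\qquad\text{for }f\ge0,\quad \operatorname{dist}(x,y)^2\le t\le1. \tag{5.3}
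$$
Put $t_0:=1/N$. The first lemma combines the greedy rule with the smoothing argument of Elkies (cf. [12]).

**Lemma 5.1.** For $t_0\le t\le2$,
$$
\sum_{j=k+1}^NP_tu_{j-1}(x_j)\le CN\big(1+\log(Nt)\big).
$$

*Proof.* For $j>k$, (3.2) gives $u_{j-1}\le w_{j-1}-w_{j-1}(x_j)$. Hence the sum is at most
$$
\sum_{i<j\le N}(G_t-G)(x_i,x_j)+C,
$$
where the constant accounts for pairs of initial points. By (5.1), $G_t-G\le t_0-(G_{t_0}-G_t)$. Positive semidefiniteness gives
$$
-\sum_{i<j\le N}(G_{t_0}-G_t)(x_i,x_j)\le\frac12\sum_{i\le N}(G_{t_0}-G_t)(x_i,x_i).
$$
The assertion follows from (5.2). ∎

The next lemma shows that a typical increment is concentrated at the smallest scale. An increment that spreads far raises $u_{j-1}$ around the later points nearby, and Lemma 5.1 limits how often this can happen.

**Lemma 5.2.** We have $\sum_{i\le N}P_{t_0}f_i(x_i)\le CN$.

*Proof.* Fix $t\in[t_0,1]$ and put $b_i:=\min\{1,P_tf_i(x_i)\}$. By property 1 and (5.2),
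$$
(P_tf_i-P_{2t}f_i)(x_i)=\int_t^{2t}\big(p_s(x_i,x_i)-P_s\sigma_i(x_i)\big)\,ds\le C .
$$
Since $f_i\ge0$, it follows that
$$
(P_tf_i-P_{2t}f_i)(x_i)\le Cb_i. \tag{5.4}
$$

Partition $M$ into at most $C/t$ sets $Q$ of diameter at most $\sqrt t$. Let $U_Q$ be the sum of the $b_i$ with $i>k$ and $x_i\in Q$. Using $0\le b_i\le1$ and then (5.3), we find
$$
U_Q^2\le U_Q+2\sum_{\substack{k<i<j\\ x_i,x_j\in Q}}b_i\le U_Q+C\sum_{\substack{j>k\\ x_j\in Q}}P_{2t}u_{j-1}(x_j).
$$
By Lemma 5.1, $\sum_QU_Q^2\le CN(1+\log(Nt))$. The Cauchy–Schwarz inequality now yields
$$
\sum_{i\le N}b_i\le k+CN\sqrt{\frac{1+\log(Nt)}{Nt}}. \tag{5.5}
$$

Let $L$ be the least integer with $2^L\ge N$, and let $T=2^L/N\ge1$. We sum (5.4) over $i$ and over $t=2^l/N$ with $0\le l<L$. By (5.5),
$$
\sum_{i\le N}(P_{t_0}f_i-P_Tf_i)(x_i)\le CkL+CN\sum_{l\ge0}\sqrt{(1+l)2^{-l}}\le CN .
$$
Finally, (3.2) and $G\ge-C$ give
$$
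\sum_{i\le N}P_Tf_i(x_i)\le C\int u_N\,d\mu\le-C\min w_N\le CN.\qquad∎
$$

### 5.2 Energy and Wasserstein distance

**Theorem 5.3 (Green energy).** Every greedy sequence on a closed surface of unit area satisfies
$$
E_N=-\frac{N\log N}{4\pi}+O(N).
$$
Moreover, $E_N$ exceeds the minimal energy of $N$ points by $O(N)$.

*Proof.* For arbitrary points, (5.1), (5.2) and positive semidefiniteness give Elkies' lower bound
$$
E_N\ge-\sum_{i\le N}G_{t_0}(x_i,x_i)-N\ge-\frac{N\log N}{4\pi}-CN .
$$
It remains to prove the matching upper bound for greedy points.

Write $I(\alpha,\beta)=\iint G\,d\alpha\,d\beta$ and $\nu_i=\delta_{x_i}-\sigma_i$. By property 1, $f_i=G\nu_i+c_i$ with a constant $c_i$. The orthogonality relation (3.1) therefore says that $I(\nu_i,\nu_j)=0$ for $i\ne j$, unless both indices are at most $k$. The exceptional terms are $O(N)$, because $\sigma_i\le N\mu$ implies $|G\sigma_i|\le CN$. By property 2 we have $\sum_iG\sigma_i=0$. Expanding $\sum_{i\ne j}I(\nu_i,\nu_j)$, we obtain
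$$
E_N=\sum_{i\le N}\big(I(\sigma_i,\sigma_i)-2G\sigma_i(x_i)\big)+O(N).
$$
Next,
$$
0\le\int f_i\,d\sigma_i=G\sigma_i(x_i)-I(\sigma_i,\sigma_i)+c_i .
$$
Together with (5.1), this bounds the $i$-th summand by
$$
c_i-G\sigma_i(x_i)\le c_i-G_{t_0}\sigma_i(x_i)+t_0=P_{t_0}f_i(x_i)-G_{t_0}(x_i,x_i)+t_0 .
$$
Summing over $i$ and applying Lemma 5.2 and (5.2) completes the proof. ∎

**Corollary 5.4 (Wasserstein distance).** The empirical measures $\mu_N=\frac1N\sum_{i\le N}\delta_{x_i}$ of a greedy sequence on a closed surface satisfy
$$
\mathcal W_2(\mu_N,\mu)\le CN^{-1/2},
$$
where $\mathcal W_2$ is the quadratic Wasserstein distance.

*Proof.* We smooth as in [24]. Let $\rho$ be the density of $P_{t_0/2}\mu_N$. The second moment bound for the heat kernel gives $\mathcal W_2(\mu_N,\rho\mu)\le C\sqrt{t_0}$. Peyre's inequality [18] states that $\mathcal W_2(\rho\mu,\mu)\le2\|\rho-1\|_{\dot H^{-1}}$. By (5.1), (5.2) and Theorem 5.3,
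$$
N^2\|\rho-1\|_{\dot H^{-1}}^2=\sum_{i,j\le N}G_{t_0}(x_i,x_j)\le E_N+\frac{N\log N}{4\pi}+CN\le CN.\qquad∎
$$

This order is optimal, since for small $c>0$ any $N$ balls of radius $cN^{-1/2}$ cover at most half of $M$.

**Example 5.5 (Logarithmic energy on the sphere).** Let each $x_{j+1}\in\mathbb S^2$ maximize $\prod_{i\le j}|y-x_i|$. The Green function of a surface is unchanged by scaling the metric, and here $2\pi G(x,y)=-\log|x-y|-\frac12+\log2$. Theorem 5.3 gives
$$
\sum_{\substack{i,j\le N\\ i\ne j}}\log\frac1{|x_i-x_j|}=\Big(\frac12-\log2\Big)N^2-\frac12N\log N+O(N).
$$
Thus all initial segments of a single greedy sequence reach the order of accuracy of constructions designed for a given $N$, such as [2]. Smale's problem asks for the much smaller excess $O(\log N)$, which we do not obtain.
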